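\documentclass[leqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hd}{\mathcal{H}^{q-2}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uom}{{\underline\omega}}
\newcommand{\ula}{{\underline\lambda}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
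\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Adiabatic calibrations, bubbling and Fueter sections]{Adiabatic calibrations, bubbling\\and Fueter sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calibrated geometry, adiabatic limits, integral currents, bubbling, $G_2$ geometry, Fueter sections}
\subjclass[2020]{53C38, 49Q15, 53C26, 58E20}

\begin{abstract}
Let $\alpha$ be a calibration and $H$ a distribution calibrated by it. Shrinking the directions orthogonal to $H$ produces forms $\alpha_\epsilon$. Kawai and Pacini showed that their adiabatic limit calibrates the vertical energy, on the planes which project positively onto $H$. We extend this to all planes and prove that it governs the actual limits of $\alpha_\epsilon$-calibrated cycles. On a Riemannian submersion, for every calibration with closed components and every homology class, (i) such cycles subconverge to a multivalued adiabatic calibrated section, (ii) all the missing energy is carried by calibrated $2$-cycles in the fibers over a closed rectifiable set of codimension two, (iii) off this set the limit is H\"older continuous, and smooth if it has degree one.

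In $G_2$ geometry it follows that associative cycles in a collapsing coassociative fibration subconverge to multivalued Fueter sections, with holomorphic curves as bubbles. In degree one the convergence is smooth away from the bubbling locus.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A common strategy in the study of special holonomy is to shrink some of the directions of a manifold. The equation for calibrated submanifolds \cite{HL} then degenerates into a simpler one, such as the Fueter equation, and one hopes to understand the first through the second \cite{Do}, \cite{Li1}.

Kawai and Pacini \cite{KP} found a general mechanism behind this degeneration: the limiting equation is again a calibrated one, for an anisotropic functional. Their limit concerns forms and equations, and they explicitly leave aside the behaviour of solutions. Our purpose is to prove that solutions converge, and to describe what is lost on the way.

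There are two parts. Sections \ref{sec:algebra}--\ref{sec:reg} deal with arbitrary calibrations, Sections \ref{sec:G2}--\ref{sec:persist} with $G_2$-manifolds.

\subsubsection*{Note:} The examples marked ($\star$) are not used in any proof.

\subsection*{Summary of Part 1.} Two notions are needed to state the results.

\subsubsection*{Adiabatic calibration.} Let $\alpha$ be a $q$-form of comass one on $(M,g)$ which calibrates a distribution $H$, and set $V=H^\perp$. Write $\alpha=\alpha_0+\alpha_2+\alpha_3+\cdots$, where $\alpha_i$ has $i$ vertical arguments. Then $\alpha_\epsilon=\sum\epsilon^{i/2}\alpha_i$ has comass one for $g_\epsilon=g|_H+\epsilon g|_V$. The main theorem of \cite{KP}, Theorem 5.2 there, says that $\alpha_2$ is bounded by the vertical energy density $\frac12|T|^2$ on the graph of any linear map $T:H\to V$. Submanifolds which achieve equality are called adiabatic calibrated. If $d\alpha_2=0$, they minimize the vertical energy among homologous immersions whose tangent planes are all graphs of this kind.

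\subsubsection*{Renormalized volume.} For a $q$-cycle $S$, let $E_\epsilon(S)$ be $\epsilon^{-1}$ times the difference between its $g_\epsilon$-volume and $\int_S\alpha_0$. If the $\alpha_i$ are closed and $S$ is $\alpha_\epsilon$-calibrated, then $E_\epsilon(S)$ is bounded in terms of the homology class. This gives no a priori bound on the $g$-volume.\\

The results of Part 1 are as follows.\\

(i) The inequality of Kawai and Pacini holds on the whole Grassmannian, for the largest lower semicontinuous extension of their integrand. Minimization therefore holds among all homologous integral cycles. On graphs the equality case is always an elliptic equation, so $C^1$ solutions are smooth. See Theorem \ref{thm:algebra} and Corollary \ref{cor:min}.

(ii) Every limit of $\alpha_\epsilon$-calibrated cycles of bounded $g$-volume is adiabatic calibrated in this extended sense. No closedness or integrability is required. See Theorem \ref{thm:volume}.

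(iii) Our main result, Theorem \ref{thm:main}, removes the volume bound when $V$ is tangent to the fibers of a Riemannian submersion $M\to B$. Suppose the $\alpha_i$ are closed. Then calibrated cycles in any fixed class $[S]$, of degree $Q$ over $B$, subconverge as $\epsilon\to0$ to a $Q$-valued adiabatic calibrated section $u$, and
\[
\la[\alpha_2],[S]\ra=\frac12\int_B|\nabla u|^2+\int_Z\mathrm{Area}(K_b)\,d\Hd(b).
\]
Here $Z\subset B$ is closed and $(q-2)$-rectifiable, and $K_b$ is a calibrated $2$-cycle in the fiber over $b$.

(iv) The same theorem shows that $u$ is H\"older continuous off $Z$, and smooth there if $Q=1$. If moreover $\alpha=\alpha_0+\alpha_2$, the cycles converge smoothly off $Z$.

\subsection*{Summary of Part 2.} A $G_2$-structure always has the form $\alpha_0+\alpha_2$, and its adiabatic calibrated sections are the Fueter sections.\\

(v) Associative cycles of any degree and bounded energy subconverge to Fueter sections, with holomorphic bubbles. Here the result is local on $B$ and the structure may depend on $\epsilon$, so it applies to Donaldson's collapsing K3 fibrations away from singular fibers. See Theorem \ref{thm:G2}.

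(vi) Conversely, nondegenerate compact adiabatic calibrated immersions are limits of associative ones. Degenerate ones need not be. See Section \ref{sec:persist}.

\subsection*{Additional comments.} Items (i), (ii) and (vi) are elementary; the work lies in (iii) and (iv). The set $Z$ can have positive $\Hd$-measure (Example \ref{ex:bubble}). Smooth convergence off $Z$ is false for general $\alpha$ (Example \ref{ex:fibers}).

\subsection*{Comparisons with the literature.} The Fueter equation is derived as a formal limit of the associative equation in \cite[Section 2.3]{Li1} and in \cite{KP}. The closest convergence results we know are the following.\\

1. Li \cite{Li2} studies associative cycles in Donaldson's fibrations whose $g_\epsilon$-volume is $O(\epsilon)$. This is the case $Q=0$, in which there is no limiting section. He proves a monotonicity formula and shows that the limit is a gradient cycle weighted by classes of holomorphic curves. We extend his description of the limit measure to all degrees and all calibrations. His results on Hausdorff convergence, on the graph structure of the limit, and on special Lagrangians are not contained in ours.

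2. For sequences of solutions of the Fueter equation itself, compactness is due to Walpuski \cite{Wa}, following Lin \cite{Lin}, and the energy identity to Bellettini and Tian \cite{BT}; see also \cite{Rz}. Our cycles solve a different equation for each $\epsilon$, and need be neither smooth nor graphical. Their bubbles need not be spheres.

3. Several tools are borrowed. Splitting a limit into a graph and a vertical part is the viewpoint of Cartesian currents \cite{GMS}. The $BV$ estimate for slices comes from \cite{JS}, \cite{AK}, and is used to construct multivalued maps in \cite{DS}. Rectifiability rests on White's theorem \cite{Wh}. Monotonicity is obtained from a radial primitive of the calibration, as in \cite{Wa}, \cite{Li2}.

\subsection*{Outlook.} Three things are not proved here. For $Q\ge2$ we neither estimate the dimension of the branch set nor obtain smooth convergence. Without a Riemannian submersion we need the volume bound in (ii). Finally, we do not treat singular fibers.

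\part{General theory.}

\section{Adiabatic calibrations on the whole Grassmannian}\label{sec:algebra}

Throughout Part 1 we work with the following objects:
\begin{itemize}
\item a closed Riemannian manifold $(M,g)$ of dimension $q+r$, with $q\ge2$, $r\ge1$;
\item a semi-calibration $\alpha$ of degree $q$, i.e.\ a smooth form of comass at most one;
\item a distribution $H$ of $q$-planes calibrated by $\alpha$, with complement $V=H^\perp$.
\end{itemize}
We keep the notation $\alpha_i$, $\alpha_\epsilon$, $g_\epsilon$, with $0<\epsilon\le1$. Recall from \cite[Section 5]{KP} that $\alpha_1=0$. Constants $C$ depend only on these data and, later, on the degree $Q$.

\subsection{Pointwise estimates}
Decompose a $q$-vector as $\xi=\sum\xi_i$, with $\xi_i\in\Lambda^{q-i}H\otimes\Lambda^iV$. Let $\be$ be the positive unit $q$-vector of $H$. Endomorphisms of $TM$, in particular elements $T\in H^*\otimes V$, act on multivectors as derivations. We identify $\xi_0$ with the number $\alpha_0(\xi)$, and $\Lambda^{q-1}H\otimes V$ with $H^*\otimes V$ through the isometry $T\mapsto T\be$. The graph of $T$ is spanned by
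\[
\xi(T)=\be+T\be+\tfrac12T(T\be)+\cdots.
\]

\begin{definition}
Let $|\xi|_\epsilon$ be the $g_\epsilon$-norm of a simple $q$-vector $\xi$. Its \textbf{energy density} is $e_\epsilon(\xi)=(|\xi|_\epsilon-\xi_0)/\epsilon\ge0$. Set
\[
\bar f(\xi)=\lim_{\epsilon\to0}e_\epsilon(\xi)=
\begin{cases}
|\xi_1|^2/(2\xi_0)&\text{if }\xi_0>0,\\
|\xi_2|&\text{if }\xi_0=0,\ \xi_1=0,\\
+\infty&\text{otherwise.}
\end{cases}
\]
Define a symmetric endomorphism $\cP$ of $H^*\otimes V$ by
\begin{equation}\label{eq:P}
\la\cP T,T'\ra=\la T,T'\ra-\alpha_2\bigl(T'(T\be)\bigr).
\end{equation}
\end{definition}

On unit $q$-vectors with $\xi_0>0$, $\bar f$ is the integrand $f$ of \cite[Theorem 5.2]{KP}.

\begin{lemma}\label{lem:point}
Let $\xi$ be simple, and write $e_\epsilon=e_\epsilon(\xi)$.
\begin{enumerate}
\item $|\xi_1|^2\le2e_\epsilon|\xi|_\epsilon$, and $\epsilon^{i/2-1}|\xi_i|\le Ce_\epsilon$ for $i\ge2$.
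\item For all $T\in H^*\otimes V$ and all unit simple $h\in\Lambda^{q-2}H$, $v\in\Lambda^2V$,
\[
\la T,\xi_1\ra-\tfrac12|T|^2\xi_0\le(1+\tfrac\epsilon2|T|^2)\,e_\epsilon,\qquad \la\xi_2,h\wedge v\ra\le e_\epsilon.
\]
\item There are smooth linear bundle maps $\ell_i$ such that, if $\alpha_\epsilon(\xi)=|\xi|_\epsilon$, then
\begin{equation}\label{eq:cal}
e_\epsilon=\sum_{i\ge2}\epsilon^{i/2-1}\alpha_i(\xi),\qquad
\cP\xi_1=\sum_{i\ge2}\epsilon^{(i-1)/2}\ell_i(\xi_i).
\end{equation}
In particular $|\cP\xi_1|\le C\sqrt\epsilon\,e_\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $\xi$ by the simple vector $\sum\epsilon^{i/2}\xi_i$ and $T$ by $\sqrt\epsilon\,T$, we may assume $\epsilon=1$, and then $|\xi|=1$. In terms of principal angles $\theta_a\in[0,\pi/2]$,
\begin{equation}\label{eq:angles}
\xi=\pm\bigwedge_{a=1}^q(\cos\theta_a\,h_a+\sin\theta_a\,v_a),
\end{equation}
where $\{h_a\}$ is a positive orthonormal basis of $H$ and the $v_a\in V$ with $\theta_a\ne0$ are orthonormal.

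(1) We have $|\xi_1|^2\le1-\xi_0^2\le2(1-\xi_0)$. For $i\ge2$, $|\xi_i|\le C\max_a\sin^2\theta_a\le C(1-\xi_0^2)$.

(2) By (1), $\la T,\xi_1\ra\le e_1+\frac12|T|^2$, and $1=\xi_0+e_1$. This gives the first inequality. For the second, write $\be=h\wedge h'$ with $h'$ a unit $2$-vector orthogonal to $h$. The contraction of $\xi$ with $h$ is a simple $2$-vector of norm at most one. By Wirtinger's inequality its inner product with $h'+v$ is at most one. That inner product is $\xi_0+\la\xi_2,h\wedge v\ra$.

(3) The first identity is immediate. Since $\xi$ maximizes $\alpha$ on the Grassmannian, $\alpha((T-T^*)\xi)=0$ for each $T\in H^*\otimes V$. The component $\xi_0$ contributes nothing, as $\alpha_1=0$. The component $\xi_1$ contributes $\alpha_2(T\xi_1)-\la T,\xi_1\ra=-\la\cP\xi_1,T\ra$. The other terms are bilinear in $T$ and $\xi_i$, $i\ge2$.
\end{proof}

\subsection{The calibration inequality}
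We will use the following standard fact.

\begin{lemma}\label{lem:elliptic}
Let $\mathcal L$ be a linear map on matrices with $|\mathcal LA|\ge c|A|$ for all $A$ of rank one, $c>0$. Let $w$ be a $C^1$ solution, on a ball, of a smooth system $\mathcal E(x,w,Dw)=0$. Suppose that $\partial_A\mathcal E(x,w,A)$ is sufficiently close to $\mathcal L$ on a convex set containing the $1$-jet of $w$. Then $w$ is smooth, with interior estimates depending only on $c$, $\|w\|_{C^1}$, the ball and the derivatives of $\mathcal E$.
\end{lemma}

\begin{proof}
The operator $\mathrm{div}\,\mathcal L^*\mathcal LD$ satisfies the Legendre--Hadamard condition. Take difference quotients in $\mathrm{div}\,\mathcal L^*\mathcal E(x,w,Dw)=0$. The interior $L^p$ estimate for this operator absorbs the perturbation and bounds $w$ in $W^{2,p}$, for a fixed $p$ larger than the dimension. Schauder estimates do the rest; see \cite[Chapters 5 and 7]{GM}.
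\end{proof}

\begin{theorem}\label{thm:algebra}
\begin{enumerate}
\item For every simple $q$-vector, $\alpha_2(\xi)\le\bar f(\xi)$. The function $\bar f$ is the largest lower semicontinuous extension of $f$ to the oriented Grassmannian.
\item We have $(\bar f-\alpha_2)(\xi(T))=\frac12\la\cP T,T\ra$. Hence the graph of $T$ is adiabatic calibrated if and only if $\cP T=0$.
\item If $T$ has rank one, then $|\cP T|\ge|T|$. Every adiabatic calibrated $C^1$ submanifold with $\xi_0>0$ is smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) As in \cite{KP}, subtract $\xi_0$ from $\alpha_\epsilon(\xi)\le|\xi|_\epsilon$, divide by $\epsilon$ and let $\epsilon\to0$. Next we claim that
\begin{equation}\label{eq:sup}
\bar f(\xi)=\sup_{T,h,v}\ \max\bigl\{\la T,\xi_1\ra-\tfrac12|T|^2\xi_0,\ \la\xi_2,h\wedge v\ra\bigr\}.
\end{equation}
Lemma \ref{lem:point}(2) gives ``$\ge$''. The first family gives equality unless $\xi_0$ and $\xi_1$ both vanish. In that case at least two angles in \eqref{eq:angles} equal $\pi/2$, so $\xi_2$ is a multiple of some $h\wedge v$ and the second family gives equality. Thus $\bar f$ is lower semicontinuous.

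For maximality, take a unit $\xi$ with $\xi_0=0$, $\xi_1=0$. Absorb the sign in \eqref{eq:angles} into a $v_a$ with $\theta_a=\pi/2$, and replace each right angle by $\pi/2-t$. The resulting planes have $\xi_0>0$, and $f=\frac12\prod\cos\theta_a\sum\tan^2\theta_a\to|\xi_2|$ as $t\to0$.

(2) The identity is \eqref{eq:P}. By (1), $\cP\ge0$.

(3) If $T$ has rank one then $T(T\be)=0$, so $\la\cP T,T\ra=|T|^2$. Near a point of the submanifold, choose coordinates whose coordinate planes at that point are the tangent plane $\Pi$ and $V$, and write it as a graph. The linearization of $\cP T=0$ at that point is $A\mapsto\cP(A\circ(p_H|_\Pi)^{-1})$, where $p_H$ is the projection onto $H$. Lemma \ref{lem:elliptic} applies on a small ball.
\end{proof}

Part (2) is \cite[Corollary 5.7(2)]{KP} without the ``equality property'' assumed there.

\section{Limits of bounded volume}

We refer to \cite{Fe} for currents. A \textbf{cycle} is an integral current without boundary. For a $q$-cycle $S$ we write $\|S\|$ for its mass measure and $\xi$ for its unit tangent $q$-vector, both with respect to $g$. Set
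\[
E_\epsilon(S)=\int e_\epsilon(\xi)\,d\|S\|,\qquad VE(S)=\int\bar f(\xi)\,d\|S\|,\qquad \mathrm{Vol}^H(S)=\int|\xi_0|\,d\|S\|.
\]
We call $S$ \textbf{$\alpha_\epsilon$-calibrated} if $\alpha_\epsilon(\xi)=|\xi|_\epsilon$ almost everywhere, and \textbf{adiabatic calibrated} if $\alpha_2(\xi)=\bar f(\xi)$ almost everywhere. Integrating Theorem \ref{thm:algebra}(1) extends \cite[Corollaries 5.3 and 5.8]{KP} to unrestricted homology classes.

\begin{corollary}\label{cor:min}
Let $S$ be an adiabatic calibrated cycle. If $d\alpha_2=0$, it minimizes $VE$ among all cycles in its real homology class. If $\alpha=\alpha_0+\alpha_2$ and $d\alpha=0$, it minimizes $VE+\mathrm{Vol}^H$ among them.
\end{corollary}

\begin{theorem}\label{thm:volume}
Let $\epsilon_j\to0$ and let $S_j$ be $\alpha_{\epsilon_j}$-calibrated cycles of bounded $g$-mass. Then a subsequence converges to an adiabatic calibrated cycle $S$, and $e_{\epsilon_j}\|S_j\|\to\bar f\,\|S\|$ as measures on $M$. In particular $E_{\epsilon_j}(S_j)\to VE(S)$.
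\end{theorem}

\begin{proof}
The Federer--Fleming compactness theorem provides $S$. By \eqref{eq:cal}, $e_{\epsilon_j}=\alpha_2(\xi)+O(\sqrt{\epsilon_j})$ on $S_j$. Hence $e_{\epsilon_j}\|S_j\|\to\alpha_2(\xi)\|S\|$. Apply Lemma \ref{lem:point}(2) with continuous local sections $T,h,v$. The left-hand sides are linear in $\xi$, so they pass to the limit, and are at most $\alpha_2(\xi)$ almost everywhere on $S$. Using countably many sections and \eqref{eq:sup}, we obtain $\bar f\le\alpha_2$ almost everywhere on $S$. The reverse inequality is Theorem \ref{thm:algebra}.
\end{proof}

\section{Limits over a Riemannian submersion}\label{sec:section}

From now on $q\ge3$, and $\pi:M\to B$ is a Riemannian submersion onto a connected oriented manifold, with $V=\ker d\pi$ and $\alpha_0=\pi^*\vol_B$. (For $q=2$, Lemma \ref{lem:point}(1) bounds the mass by the energy and the degree, and Theorem \ref{thm:volume} applies.) We write $X_b=\pi^{-1}(b)$, and identify $H$ with $\pi^*TB$.

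\subsection{The main theorem}
A form $\beta\in\Gamma(\Lambda^{q-2}H^*\otimes\Lambda^2V^*)$ and an element $L\in\Lambda^{q-2}T_bB$ define a $2$-form $\beta_L=\beta(L\wedge\cdot)$ on $X_b$. We call $\beta$ \textbf{fiberwise closed} if every $\beta_L$ is closed; this holds if $d\beta=0$. Set $\omega_L=(\alpha_2)_L$. We identify oriented planes with unit simple multivectors. For such $L$, $\omega_L$ has comass at most one by Theorem \ref{thm:algebra}(1).

\begin{definition}
A \textbf{$Q$-valued Sobolev section} is a measurable map $b\mapsto u(b)=\sum_{l=1}^Q\delta_{u_l(b)}$, with $u_l(b)\in X_b$, with the following property. There is a Borel section $T$ of $H^*\otimes V$ such that $|\nabla u|^2:=\sum_l|T(u_l)|^2$ is integrable and, for every $\psi\in C^1(M)$, the function $\psi(u):=\sum_l\psi(u_l)$ has weak derivative
\begin{equation}\label{eq:sobolev}
d(\psi(u))=\sum_l d\psi_{u_l}\circ(\id+T(u_l)).
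\end{equation}
We call $u$ adiabatic calibrated if $\cP T(u_l)=0$ almost everywhere, for all $l$.
\end{definition}

Testing \eqref{eq:sobolev} on a countable dense set of functions determines $T(u_l)$ almost everywhere. For $Q=1$ this is the usual notion of a $W^{1,2}$ section. For $Q=0$ the section is empty.

A cycle $S$ has \textbf{degree} $Q$ if $\pi_*S=Q[B]$. Given $\epsilon_j$ and $S_j$, the \textbf{energy measures} on $B$ are $\mu_j=\pi_*(e_{\epsilon_j}\|S_j\|)$.

\begin{theorem}\label{thm:main}
Assume that $\alpha_2$ is fiberwise closed. Let $\epsilon_j\to0$ and let $S_j$ be $\alpha_{\epsilon_j}$-calibrated cycles of degree $Q\ge0$ such that
\begin{equation}\label{eq:hyp}
\sup_jE_{\epsilon_j}(S_j)<\infty,\qquad E_{\epsilon_j}(S_j)-S_j(\alpha_2)\to0.
\end{equation}
Then there exist a subsequence, an adiabatic calibrated $Q$-valued Sobolev section $u$, and a closed, countably $(q-2)$-rectifiable set $Z\subset B$ with $\Hd(Z)<\infty$, such that the following hold.
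\begin{enumerate}
\item For almost every $b$, the slices $\la S_j,\pi,b\ra$ converge to $u(b)$.
\item We have
\[
\mu_j\to\tfrac12|\nabla u|^2\vol_B+\Theta\,\Hd\res Z.
\]
For $\Hd$-almost every $b\in Z$, $\Theta(b)$ is the mass of a nonzero $2$-cycle $K_b$ in $X_b$ calibrated by $\omega_L$, where $L$ is the tangent plane $T_bZ$ with an orientation.
\item On $B\setminus Z$ the section $u$ is locally H\"older continuous. It is smooth on the open dense subset where the number of its distinct values is locally constant. If $Q=1$, it is thus smooth on $B\setminus Z$.
\item Suppose $Q=1$ and $\alpha=\alpha_0+\alpha_2$. Over any compact subset of $B\setminus Z$, $S_j$ is eventually the graph of a smooth section $u_j$, and $u_j\to u$ in $C^\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{eq:cal}, $E_{\epsilon_j}(S_j)=\sum_{i\ge2}\epsilon_j^{i/2-1}S_j(\alpha_i)$. So all the hypotheses hold if the $\alpha_i$ are closed and the $S_j$ are homologous. (The degree is then nonnegative, since $Q\,\vol(B)+\epsilon_jE_{\epsilon_j}(S_j)$ is the $g_{\epsilon_j}$-mass of $S_j$.) Taking total masses in (2) gives the identity in the Introduction.
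\end{remark}

The proof occupies the rest of Part 1. We pass to subsequences without relabeling.

\subsection{Charts and rescaling}\label{ss:charts}
A form has \textbf{vertical degree at most $k$} if it vanishes whenever $k+1$ of its arguments are vertical. This condition does not involve $H$. Set $\hat\mu_j=\mu_j+\vol_B$. Since $\pi_*(\xi_0\|S_j\|)=Q\vol_B$, we have $\pi_*(|\xi|_{\epsilon_j}\|S_j\|)=Q\vol_B+\epsilon_j\mu_j$. Lemma \ref{lem:point}(1) then gives, for all $N\ge1$,
\begin{align}
\pi_*\bigl((|\xi_0|+|\xi_1|+|\xi_2|)\|S_j\|\bigr)&\le C\hat\mu_j,\label{eq:two}\\
\pi_*\bigl((|\xi_0|+|\xi_1|)\|S_j\|\bigr)&\le(N^{-1}+2N\epsilon_j)\mu_j+2NQ\vol_B.\label{eq:one}
\end{align}
We may therefore assume that $e_{\epsilon_j}\|S_j\|$ and $\xi_i\|S_j\|$, $i\le2$, converge as measures on $M$. Let $\mu=\lim\mu_j$ and $\hat\mu=\mu+\vol_B$. For a continuous $q$-form $\beta$ of vertical degree at most two, set
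\[
\lambda_j^\beta=\pi_*(\beta(\xi)\|S_j\|),\qquad\lambda^\beta=\lim\lambda_j^\beta.
\]

Fix a small $\rho_0>0$. Given $b\in B$, take normal coordinates $x$ on the ball $D_{\rho_0}(b)$ and set $t=|x|$. Horizontal transport along rays identifies the preimage of this ball with $D_{\rho_0}\times X$, where $X=X_b$. We call this a \textbf{standard chart}, and write $p$ for the projection onto $X$. The field $\partial_t$ is horizontal, and $H$ differs from the product distribution by $O(t)$. If $\beta$ is fiberwise closed, freezing its coefficients at $b$ gives a closed form
\[
\bar\beta=\sum_{|I|=q-2}dx^I\wedge\beta_I,\qquad\beta_I\in\Omega^2(X).
\]
The difference $\beta-\bar\beta$ is $O(t)$ and has vertical degree at most two.

To \textbf{rescale by $s$} means to use the coordinates $x/s$ and the data $(s^{-2}g_{s^2},s^{-q}\alpha_{s^2},H)$. An $\alpha_\epsilon$-calibrated cycle is calibrated for the new data with parameter $\epsilon/s^2$, and its energy measure is multiplied by $s^{2-q}$. As $s\to0$ the rescaled data converge smoothly, on compact subsets of $\rl^q\times X$, to translation invariant data with the product metric and the product distribution.

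\subsection{The limit section}
For a Sobolev section $u$ and a $q$-form $\beta$ of vertical degree at most two, let $\beta(u)\in L^1(B)$ be the sum of the values of $\beta(\xi(T))$ at the points $u_l$.

\begin{proposition}\label{prop:section}
There is an adiabatic calibrated $Q$-valued Sobolev section $u$ satisfying Theorem \ref{thm:main}(1). Moreover $\mu\ge\frac12|\nabla u|^2\vol_B$, and $\lambda^\beta=\beta(u)\vol_B$ whenever $\beta$ has vertical degree at most one.
\end{proposition}

\begin{proof}
The slice $S_j(b)=\la S_j,\pi,b\ra$ is an integral $0$-current of total multiplicity $Q$, and
\[
\int_B\M(S_j(b))=\int|\xi_0|\,d\|S_j\|\le Q\,\vol(B)+\epsilon_j\mu_j(B).
\]
So, along a subsequence, almost every slice is eventually a sum of $Q$ positive points. For $\psi\in C^1(M)$ and a $(q-1)$-form $\eta$ on $B$,
\begin{equation}\label{eq:BV}
\int_BS_j(b)(\psi)\,d\eta=-S_j(d\psi\wedge\pi^*\eta).
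\end{equation}
By \eqref{eq:two} the functions $S_j(\cdot)(\psi)$ are bounded in $BV$. We may assume that they converge in $L^1$ and almost everywhere, for $\psi$ in a countable dense set. This defines $u$, and shows that $\xi_0\|S_j\|$ converges to $\sigma=\int_Bu(b)\,\vol_B$.

Let $\nu=\lim\xi_1\|S_j\|$ and $\mathfrak e=\lim e_{\epsilon_j}\|S_j\|$. By Lemma \ref{lem:point}(2), $\la T',\nu\ra-\frac12|T'|^2\sigma\le\mathfrak e$ for every continuous section $T'$. Taking the supremum shows that $\nu=T\sigma$ for some $T$ with $\frac12|T|^2\sigma\le\mathfrak e$. Lemma \ref{lem:point}(3) gives $\cP T=0$. The claim on $\lambda^\beta$ follows, and the limit of \eqref{eq:BV} is \eqref{eq:sobolev}.
\end{proof}

\section{Bubbling and the energy identity}\label{sec:bubble}

It remains to understand forms of vertical degree two. We will use two known results.

\smallskip
\emph{Isoperimetric inequality} \cite[4.4.2]{Fe}. There is $m_0>0$ such that, in every fiber, a $1$-cycle of mass $m\le m_0$ bounds an integral current of mass at most $Cm^2$, and a $2$-cycle of mass at most $m_0$ is a boundary.

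\smallskip
\emph{Rectifiable slices theorem} \cite{Wh}. Let $A$ be a real flat $k$-chain of finite mass in $\rl^q$. Suppose that almost every slice of $A$ by a $(q-k)$-plane parallel to a coordinate plane is an atomic measure. Then $\|A\|=\theta\,\mathcal H^k\res R$ for a function $\theta$ on a countably $k$-rectifiable set $R$.

\subsection{Two-dimensional slices}
We have no bound on the mass of $S_j$, but we do have one on its $2$-dimensional slices. Work in a standard chart. Let $Du_l=T(u_l)+O(t)$ be the derivative of the $X$-component of $u_l$, and set $|Du|=\sum_l|Du_l|$. A closed $2$-form $\gamma$ on $X$ defines $(q-2)$-currents on the base:
\[
\Gamma^\gamma(\eta)=\lim_jS_j(\eta\wedge\gamma),\qquad G^\gamma(\eta)=\int(\eta\wedge\gamma)(u)\,\vol_B.
\]
We have $\partial\Gamma^\gamma=0$ and $\|\Gamma^\gamma\|\le C\sup|\gamma|\,\hat\mu$. Split the coordinates as $(y,z)\in\rl^{q-2}\times\rl^2$, compatibly with the orientation, and let $U=U'\times U''$ be a product of balls relatively compact in $D_{\rho_0}$.

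\begin{lemma}\label{lem:slices}
For almost every $y\in U'$ there is a $2$-cycle $\Sigma_y$ in $U''\times X$ with the following properties.
\begin{enumerate}
\item The slice $\kappa_y$ of $\Gamma^\gamma$ at $y$ is the measure $\pi_*(\Sigma_y\res\gamma)$.
\item $\Sigma_y$ is the sum of the graph of $u(y,\cdot)$, with tangent planes given by the $Du_l$, and of a current which is tangent to the fibers and lies over a null set.
\item $\M(\Sigma_y)\le m(y)$, for a function $m$ with $\int m\,dy\le C\hat\mu(\overline U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma_{j,y}$ be the slices of $S_j$. Write their tangent $2$-vectors as $\zeta_0+\zeta_1+\zeta_2$ in the product splitting. Disintegrate $\hat\mu_j$ with respect to $dy$, discarding the singular part. This gives measures $\hat\mu_{j,y}$ with $\int\hat\mu_{j,y}(U'')\,dy\le\hat\mu_j(U)$. By \eqref{eq:two} and \eqref{eq:one}, for almost every $y$ and all integers $N\ge1$,
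\begin{equation}\label{eq:sliced}
\pi_*\|\Sigma_{j,y}\|\le C\hat\mu_{j,y},\qquad
\pi_*(|\zeta_1|\,\|\Sigma_{j,y}\|)\le C(N^{-1}+N\epsilon_j)\hat\mu_{j,y}+CN\,dz.
\end{equation}
Let $\chi\in C_c^1(U'')$. For a compactly supported $(q-3)$-form $\eta$ on $U'$,
\begin{equation}\label{eq:BV2}
\int\Sigma_{j,y}(\chi\gamma)\,d\eta=\pm S_j(\eta\wedge d\chi\wedge\gamma).
\end{equation}
So $y\mapsto\Sigma_{j,y}(\chi\gamma)$ is bounded in $BV$, and converges in $L^1$ to its weak limit $\kappa_y(\chi)$. By the proof of Proposition \ref{prop:section}, $\Sigma_{j,y}(\psi\,dz)$ converges in $L^1$ to $\int\psi(u(y,z))\,dz$. We may assume that both converge for almost every $y$, for $\chi$ and $\psi$ in countable dense sets.

Set $m(y)=C\liminf_j\hat\mu_{j,y}(U'')$, which is integrable by Fatou's lemma. For almost every $y$, choose a subsequence realizing this lower limit along which $\Sigma_{j,y}$ converges to a cycle $\Sigma_y$. Then (1) and (3) hold, and the $0$-dimensional slices of $\Sigma_y$ are the $u(y,z)$.

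Let $j\to\infty$ and then $N\to\infty$ in \eqref{eq:sliced}. We find that $\pi_*(|\zeta_1|\,\|\Sigma_y\|)$ is absolutely continuous. By the area formula, the part of $\Sigma_y$ where $\zeta_0=0$ lies over a null set. Hence $\zeta_1=0$ there too, and this part is tangent to the fibers. The other part is carried by the graph of $u(y,\cdot)$. Since $\partial\Sigma_y=0$, its slopes satisfy \eqref{eq:sobolev} in the $z$-variables. For almost every $y$ so do the slopes given by the $Du_l$, and therefore the two agree.
\end{proof}

Given a disc $\Delta\subset U''$, let $P$ be the push-forward under $p$ of the part of $\Sigma_y$ over $\Delta$. For a fixed center and almost every radius, $P$ is an integral current. By Lemma \ref{lem:slices}, $\partial P$ is carried by the values of $u(y,\cdot)$ on $\partial\Delta$, and
\begin{equation}\label{eq:disc}
P(\gamma)=\kappa_y(\Delta),\qquad\M(\partial P)\le\int_{\partial\Delta}|Du|.
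\end{equation}

\begin{proposition}\label{prop:rect}
Let $\beta$ be fiberwise closed over an open subset of $B$. There exist a countably $(q-2)$-rectifiable set $R$ and a real function $\theta$ such that, on that subset,
\[
\lambda^\beta=\beta(u)\vol_B+\theta\,\Hd\res R.
\]
\end{proposition}

\begin{proof}
We first show that $\Gamma^\gamma-G^\gamma$ is rectifiable. It is the difference of a locally normal current and an $L^1$ current. After multiplication by a cutoff it is thus a flat chain of finite mass \cite[4.1.18]{Fe}. By Lemma \ref{lem:slices}, its slice at $y$ is the singular part of $\kappa=\kappa_y$. By White's theorem it suffices to show that this is atomic whenever $Du(y,\cdot)\in L^2$.

Suppose it is not. Choose a point which is typical for its non-atomic part, and let $\Delta_a$ be the disc of radius $a$ about it. As $a\to0$,
\[
\pi_*\|\Sigma_y\|(\Delta_a)\to0,\qquad
\frac{|\kappa(\Delta_a)|}{|\kappa|(\Delta_a)}\to1,\qquad
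\frac{a^2+\int_{\Delta_a}|Du|^2}{|\kappa|(\Delta_a)}\to0.
\]
The last limit forces $|\kappa|(\Delta_{2s})\le4|\kappa|(\Delta_s)$ for arbitrarily small $s$. For such $s$, choose $a\in(s,2s)$ with $(\int_{\partial\Delta_a}|Du|)^2\le C\int_{\Delta_{2s}}|Du|^2$. Let $P$ be as in \eqref{eq:disc} for $\Delta_a$, and let $P'$ be an isoperimetric filling of $\partial P$. The cycle $P-P'$ has small mass, so it is a boundary. Hence
\[
|\kappa(\Delta_a)|=|P'(\gamma)|\le C\sup|\gamma|\int_{\Delta_{2s}}|Du|^2=o\bigl(|\kappa|(\Delta_a)\bigr),
\]
a contradiction.

Now consider the measure $\lambda^\beta-\beta(u)\vol_B$, for any continuous $\beta$ of vertical degree at most two. It is linear in $\beta$, and its total variation is bounded by a multiple of $\sup|\beta|$. It vanishes if $\beta$ has vertical degree at most one. We have just shown that it has the form $\theta\,\Hd\res R$ if $\beta=\eta\wedge\gamma$ with $\gamma$ closed. Modulo forms of vertical degree at most one, a fiberwise closed form is locally a uniform limit of finite sums of such products: use a partition of unity on the base. Measures of the form $\theta\,\Hd\res R$ are closed under limits in total variation, so the result follows.
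\end{proof}

\subsection{The bubbles}

\begin{lemma}\label{lem:bubble}
Let $\beta$ be fiberwise closed and let $L\subset T_bB$ be an oriented $(q-2)$-plane. Suppose that, as $s\to0$, the measures $s^{2-q}(x/s)_*\mu$ and $s^{2-q}(x/s)_*\lambda^\beta$ converge to $\Theta\,\Hd\res L$ and $\theta\,\Hd\res L$, for constants $\Theta,\theta$. Then there is a $2$-cycle $K$ in $X_b$ with $K(\beta_L)=\theta$ and $\M(K)\le\Theta$.
\end{lemma}

\begin{proof}
Rescale $S_j$ by $s_j$, where $s_j\to0$ so slowly that $\epsilon_j/s_j^2\to0$ and the rescaled measures $\mu_j$, $\lambda_j^\beta$ have the stated limits. We keep the same notation for the rescaled objects. By \eqref{eq:two}, on forms of vertical degree at most two we may replace the rescaled data by the product data, and $\beta$ by $\bar\beta$, with errors tending to zero. Choose coordinates $(y,z)$ with $L=\{z=0\}$. By Lemma \ref{lem:point}(1),
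\begin{equation}\label{eq:away}
\int_{A\times X}(|\xi_1|+|\xi_2|)\,d\|S_j\|\to0\quad\text{for every compact }A\subset\rl^q\setminus L.
\end{equation}

Each current $\eta\mapsto S_j(\eta\wedge\beta_I)$ is closed and has locally bounded mass. By \eqref{eq:away} any limit is supported in $L$. By the constancy theorem \cite[4.1.31]{Fe} it is a multiple of $[L]$. So the only term of $\bar\beta$ which contributes to the limit of $\lambda^\beta_j$ is $dy\wedge\beta_L$, and the multiple corresponding to $\beta_L$ is $\theta$.

Let $\chi(z)$ be a cutoff equal to $1$ for $|z|\le1$ and supported in $|z|<2$. We have shown that $y\mapsto\Sigma_{j,y}(\chi\beta_L)$ converges weakly to the constant $\theta$. By \eqref{eq:BV2} it converges in $L^1(\{|y|<1\})$.

Let $P_{j,y,a}$ be the push-forward under $p$ of $\Sigma_{j,y}\res\{|z|<a\}$. Take averages over $|y|<1$ and $1<a<2$. By \eqref{eq:away} and the previous paragraph, the average of
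\[
r_{j,y,a}=\M(\partial P_{j,y,a})+|P_{j,y,a}(\beta_L)-\theta|
\]
tends to zero. The second inequality in Lemma \ref{lem:point}(2), with $h=L$, shows that the average of $\M(P_{j,y,a})$ is at most $\Theta+o(1)$. Let $N_j\to\infty$ slowly, and choose $(y_j,a_j)$ at which $\M(P_{j,y,a})+N_jr_{j,y,a}$ does not exceed its average. A subsequence of $P_{j,y_j,a_j}$ converges to the required cycle.
\end{proof}

Let $\mu^s$ be the singular part of $\mu$ with respect to $\vol_B$.

\begin{proposition}\label{prop:identity}
\begin{enumerate}
\item Let $\beta$ be fiberwise closed, with $\beta_L$ of comass at most one for every oriented plane $L$. Then $\lambda^\beta\le\beta(u)\vol_B+\mu^s$.
\item We have $\mu=\lambda^{\alpha_2}=\frac12|\nabla u|^2\vol_B+\Theta\,\Hd\res R$, with $R$ countably rectifiable. For almost every $b\in R$, $\Theta(b)$ is the mass of a $2$-cycle in $X_b$ calibrated by $\omega_{T_bR}$.
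\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $R$, $\theta$ be as in Proposition \ref{prop:rect}. Cover $R$ by countably many $C^1$ submanifolds, and differentiate $\mu$ and $\lambda^\beta$ with respect to their volume measures. The hypothesis of Lemma \ref{lem:bubble} then holds at almost every $b\in R$, with $L=T_bR$ and with $\Theta$ the Radon--Nikodym derivative of $\mu$ along $R$. Thus
\begin{equation}\label{eq:chain}
\theta(b)=K(\beta_L)\le\M(K)\le\Theta(b).
\end{equation}
Since $\Theta\,\Hd\res R\le\mu^s$, this proves (1).

(2) Take $\beta=\alpha_2$. As $\cP T=0$, we have $\alpha_2(u)=\frac12|\nabla u|^2$. By \eqref{eq:chain} and Proposition \ref{prop:section},
\[
\lambda^{\alpha_2}\le\tfrac12|\nabla u|^2\vol_B+\Theta\,\Hd\res R\le\mu.
\]
The two ends have the same total mass, by \eqref{eq:hyp}. So equality holds here, and almost everywhere in \eqref{eq:chain}.
\end{proof}

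The last step is what allows arbitrary calibrations. The terms $\alpha_3,\dots,\alpha_q$ are never shown to be small locally; only their total integrals are used.

\section{Monotonicity and regularity}\label{sec:reg}

\subsection{The monotonicity formula}
In a standard chart about $b$, write $|\nabla_tu|^2=\sum_l|T(u_l)\partial_t|^2$.

\begin{proposition}\label{prop:mono}
For suitable $C$ and $\rho_0$, the function $\Phi_b(\rho)=e^{C\rho}\rho^{2-q}\hat\mu(D_\rho(b))$ satisfies
\[
\Phi_b(\rho)-\Phi_b(s)\ge\frac12\int_{D_\rho\setminus D_s}t^{2-q}|\nabla_tu|^2\,\vol_B\qquad(0<s<\rho\le\rho_0).
\]
If $\alpha=\alpha_0+\alpha_2$, the corresponding function for each $\hat\mu_j$ is nondecreasing.
\end{proposition}

\begin{proof}
Write $\beta^\parallel=dt\wedge i(\partial_t)\beta$, so that $\beta^\parallel(\xi)=\beta(\partial_t\wedge i(dt)\xi)$. The map $\xi\mapsto\partial_t\wedge i(dt)\xi$ preserves simplicity and increases no norm $|\cdot|_\epsilon$. Let $\phi(t)\ge0$ be a nonincreasing cutoff, constant near $0$. By Cartan's formula,
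\[
d\bigl(\phi\,i(t\partial_t)\bar\alpha_2\bigr)=(q-2)\phi\,\bar\alpha_2+t\phi'\,\bar\alpha_2^\parallel.
\]
Evaluate $S_j$ on this form, and replace $\bar\alpha_2$ by $\alpha_2$ using \eqref{eq:two}:
\begin{equation}\label{eq:stokes}
(q-2)\int\phi\,d\lambda_j^{\alpha_2}\le\int t|\phi'|\,d\lambda_j^{\alpha_2^\parallel}+C\int t\,(\phi+t|\phi'|)\,d\hat\mu_j.
\end{equation}

Away from $b$, the form $\alpha_2^\parallel$ satisfies the hypotheses of Proposition \ref{prop:identity}(1). Its value on $\xi(T)$ is $\alpha_2(\xi(T-T'))$, where $T'=dt\otimes T\partial_t$ has rank one. If $\cP T=0$, then \eqref{eq:P} shows that this value is $\frac12|T|^2-|T'|^2$. Proposition \ref{prop:identity} therefore gives
\[
\lambda^{\alpha_2}=\mu,\qquad\lambda^{\alpha_2^\parallel}\le\mu-|\nabla_tu|^2\vol_B.
\]
Let $j\to\infty$ in \eqref{eq:stokes}, and let $\phi$ tend to the indicator of $[0,\rho)$. Set $m(\rho)=\hat\mu(D_\rho)$ and $n(\rho)=\int_{D_\rho}|\nabla_tu|^2$. Since $\rho^{2-q}\vol(D_\rho)$ is increasing for small $\rho$, we get, for almost every $\rho$,
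\[
(q-2)m+\rho n'\le\rho m'+C\rho m+C\rho^2m'.
\]
Hence $m'\ge(\frac{q-2}\rho-C)m+\frac12n'$. As $m$ is nondecreasing, this can be integrated, and gives the first claim.

If $\alpha=\alpha_0+\alpha_2$ then $\lambda_j^{\alpha_2}=\mu_j$. Moreover $\xi_0+\epsilon\,\alpha_2^\parallel(\xi)=\alpha_\epsilon^\parallel(\xi)\le|\xi|_\epsilon$, so $\lambda_j^{\alpha_2^\parallel}\le\mu_j$. The same computation now applies for fixed $j$, with $n=0$.
\end{proof}

\subsection{Regularity of the limit}
We cannot linearize the equation at a multivalued section. Instead we split each coefficient of $\bar\alpha_2$ into an exact form and a closed form which vanishes near the typical values of $u$. The first is controlled by monotonicity, the second by slicing.

\begin{proposition}\label{prop:decay}
There exist $\delta>0$ and $c_0<1$ such that, if $4s\le\rho_0$ and $\Phi_b(4s)\le\delta$, then
\[
\Phi_b(s)\le c_0\,\Phi_b(4s)+Cs^2.
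\]
\end{proposition}

\begin{proof}
Work in a standard chart about $b$, and set $E=\Phi_b(4s)$. Then $s^2\le CE$ and $s^{2-q}\int_{D_{4s}}|Du|^2\le CE$. Let $N>4$ be large. We will choose $N$ first and then $\delta$; only the constants written $C_N$ depend on $N$.

\emph{Step 1: the typical values.} For every $1$-Lipschitz function $\psi$ on $X$ we have $|d(\psi(u))|\le|Du|$. Hence, for almost every pair $x,x'\in D_{4s}$,
\[
|\psi(u(x))-\psi(u(x'))|\le\int_{[x,x']}|Du|.
\]
This holds for countably many $\psi$ at once, and thus for all. The mean square of the right-hand side over all pairs is at most $CE$. Fix a suitable $x'$, and let $Y\subset X$ be the set of values of $u(x')$. Then $w=\sum_l\dist(u_l,Y)$ satisfies
\begin{equation}\label{eq:poincare}
s^{-q}\int_{D_{4s}}w^2\le CE,\qquad|dw|\le|Du|.
\end{equation}

Start with the balls of radius $\varrho=N\sqrt E$ about the points of $Y$. Whenever two centers are within $4\varrho$ of each other, discard one and multiply $\varrho$ by $5$. We end with $\varrho\le5^QN\sqrt E$ and with balls of radius $\varrho$ whose doubles are disjoint. Their union $O$ contains the $N\sqrt E$-neighbourhood of $Y$.

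Write $\bar\alpha_2=\sum dx^I\wedge\omega_I$. On the doubled balls take the radial primitive of $\omega_I$ and the Euler vector field, in normal coordinates. Multiply both by a cutoff equal to $1$ on $O$. This gives $\vartheta_I\in\Omega^1(X)$ and a vector field $W$ with
\[
|W|\le2\varrho,\qquad\vartheta_I=\tfrac12i(W)\omega_I+O(\varrho^2).
\]
The forms $\gamma_I=\omega_I-d\vartheta_I$ are closed, bounded by $C$, and vanish on $O$. Let $\phi(t)$ be a cutoff equal to $1$ on $D_s$ and supported in $D_{2s}$. Since $\mu=\lambda^{\alpha_2}$,
\begin{equation}\label{eq:split}
\int\phi\,d\mu\le\sum_I\Gamma^{d\vartheta_I}(\phi\,dx^I)+\sum_I\Gamma^{\gamma_I}(\phi\,dx^I)+Cs^{q-1}E.
\end{equation}

\emph{Step 2: the exact part.} Apply Stokes' theorem on $S_j$. The resulting form has vertical degree one, so Proposition \ref{prop:section} applies. Using $\int_{D_{4s}}(1+|Du|)\le Cs^{q-1}\sqrt E$, we find that the first sum in \eqref{eq:split} equals
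\[
-\frac12\int\phi'\,\bigl(dt\wedge i(W)\alpha_2\bigr)(u)\,\vol_B+O\bigl(s^{q-2}(\varrho^2+s\varrho)\sqrt E\bigr).
\]
When $\cP T=0$, \eqref{eq:P} gives
\[
\bigl(dt\wedge i(W)\alpha_2\bigr)(\xi(T))=\alpha_2\bigl((dt\otimes W)(T\be)\bigr)=\la T\partial_t,W\ra.
\]
So only the radial derivative appears. By Proposition \ref{prop:mono}, the first sum is at most
\[
C_N\,s^{q-2}\Bigl(\sqrt{E\,(E-\Phi_b(s))}+E^{3/2}\Bigr).
\]

\emph{Step 3: the closed part.} Fix $I$. Use Lemma \ref{lem:slices} with $y=x^I$, $\gamma=\gamma_I$ and $U=\{|y|<2s,\,|z|<2s\}$. On $\Omega=\{|y|<2s\}\times(0,2s)$ define
\[
k(y,a)=\kappa_y(\{|z|<a\}).
\]
The measure $\partial_ak$ has mass at most $\|\Gamma^\gamma\|(U)$. The same holds, up to a constant, for the $y$-derivatives. To see this, test $\partial\Gamma^\gamma=0$ on forms with coefficient $\int_{|z|}^{2s}\chi(y,a)\,da$, where $\chi\in C_c^\infty(\Omega)$. Thus $|Dk|(\Omega)\le Cs^{q-2}E$.

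Call $(y,a)$ good if $\M(\Sigma_y)\le NE$ and if, on the circle $|z|=a$, the integral of $|Du|$ and the average of $w$ are both at most $\sqrt{NE}$. Discard the radii $a<sN^{-1/4}$, and apply Chebyshev's inequality with Lemma \ref{lem:slices}(3) and \eqref{eq:poincare}. This shows that all of $\Omega$ is good, except for a fraction $CN^{-1/4}$.

For almost every good pair, $w\le2\sqrt{NE}<N\sqrt E$ on the circle. So the current $P$ of \eqref{eq:disc} has its boundary in $O$. Let $P'$ be the cone over $\partial P$ in each ball of $O$. The cycle $P-P'$ has mass at most $C_NE$, so it is a boundary if $\delta$ is small. Hence $k(y,a)=P(\gamma_I)=P'(\gamma_I)=0$.

Thus $k$ vanishes outside a fraction $CN^{-1/4}$ of the $(q-1)$-dimensional domain $\Omega$. The Sobolev--Poincar\'e inequality in $BV$ and H\"older's inequality give $\|k\|_{L^1}\le CsN^{-1/(4q-4)}|Dk|(\Omega)$. Integrating by parts in $a$,
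\[
|\Gamma^{\gamma_I}(\phi\,dx^I)|\le Cs^{-1}\|k\|_{L^1}\le CN^{-1/(4q-4)}s^{q-2}E.
\]

\emph{Step 4: conclusion.} Inserting these estimates into \eqref{eq:split} gives
\[
\Phi_b(s)\le Cs^2+CN^{-1/(4q-4)}E+C_N\sqrt{E\,(E-\Phi_b(s))}+C_NE^{3/2}.
\]
Choose $N$ large and then $\delta$ small. By Young's inequality, $\Phi_b(s)\le Cs^2+\frac12E+C_N(E-\Phi_b(s))$. The claim follows with $c_0=(C_N+\frac12)/(C_N+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)--(3)]
Part (1) is Proposition \ref{prop:section}. Set $Z=\{b:\Phi_b(0+)>0\}$. By Proposition \ref{prop:decay}, $\Phi_b(0+)\ge\delta$ on $Z$. By monotonicity, $b\mapsto\Phi_b(0+)$ is upper semicontinuous. So $Z$ is closed, and the density bound gives $\Hd\res Z\le C\mu$ \cite[2.10.19]{Fe}. In particular $\Hd(Z)<\infty$. Comparing with Proposition \ref{prop:identity}(2), $Z$ agrees with $R\cap\{\Theta>0\}$ up to an $\Hd$-null set. This proves (2).

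Let $b\notin Z$. There is a radius $\rho$ with $\Phi_{b'}(\rho)\le\delta$ for all $b'$ near $b$. Iterating Proposition \ref{prop:decay} bounds $\Phi_{b'}(s)$ by a multiple of a positive power of $s$, uniformly in $b'$. By Morrey's Dirichlet growth theorem the functions $\psi(u)$ are H\"older continuous near $b$, uniformly over $1$-Lipschitz $\psi$. By Kantorovich duality, $u$ is H\"older continuous for the matching distance between $Q$-tuples.

The number of distinct values of $u$ is now lower semicontinuous and bounded, so it is locally constant on an open dense set. There $u$ is locally a sum of disjoint H\"older $W^{1,2}$ sections with constant multiplicities. In coordinates each solves a system $\mathcal L(x,u)Du=h(x,u)$, with $\mathcal L,h$ smooth and $\mathcal L$ injective on rank-one matrices by Theorem \ref{thm:algebra}(3). Applying $\mathrm{div}\,\mathcal L^*$ gives a linear Legendre--Hadamard system with H\"older coefficients. Schauder theory \cite[Chapter 5]{GM} shows that the section is smooth.
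\end{proof}

\subsection{Smooth convergence}
We use Allard's theorem \cite{Al} in the following form. Suppose that integral varifolds have uniformly bounded mean curvature, with respect to smoothly converging metrics, and converge to a smooth submanifold with multiplicity one. Then, on compact sets, they are eventually $C^1$ submanifolds and converge in $C^1$.

\begin{lemma}\label{lem:allard}
For every $\tau>0$ there is $\delta_1>0$ with the following property. Let $\epsilon\le\delta_1$, and let $S$ be an $\alpha_\epsilon$-calibrated cycle of degree one whose energy over $D_{2\sqrt\epsilon}(b)$ is at most $\delta_1\epsilon^{q/2-1}$. Then, over $D_{\sqrt\epsilon}(b)$, $S$ is the graph of a $C^1$ section $v$ with $\sqrt\epsilon\,|\nabla v|\le\tau$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $S_k$ with $\delta_1\to0$ and converging centers, and rescale by $\sqrt\epsilon$. The $S_k$ become cycles in $D_2\times X$, calibrated with parameter $1$ for data converging smoothly to product data, and $\int(1-\xi_0)\,d\|S_k\|\to0$.

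The functional $\M(S)-S(\alpha)$ is nonnegative and vanishes at $S_k$. Hence the first variation of the mass of $S_k$ along a field $W$ is $S_k(i(W)d\alpha)$, and the mean curvatures are uniformly bounded.

A subsequence converges to a cycle $S_\infty$, and $\|S_k\|\to\xi_0\|S_\infty\|$. By lower semicontinuity of mass, $S_\infty$ is horizontal and positively oriented, and the varifolds converge. By \eqref{eq:BV} its slices do not depend on the base point. As the degree is one, $S_\infty=D_2\times\{\mathrm{pt}\}$. Allard's theorem gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
We first fix $\tau\le1$. Let $v$ be a $C^1$ section over $D_s(b')$ with $\alpha_\epsilon$-calibrated graph, such that $s|\nabla v|\le2$ and $\sqrt\epsilon\le\tau s$. After rescaling by $s$, it solves the second equation in \eqref{eq:cal}, with $|T|\le2$ and parameter at most $\tau^2$. If $\tau$ is small, Lemma \ref{lem:elliptic} applies on balls of a definite size. It bounds all derivatives of the rescaled section on $D_{1/2}$. In particular there is $c>0$ such that, if also $s|\nabla v(b')|=1$, then the energy over $D_s(b')$ is at least $cs^{q-2}$. Here we use $e_\epsilon\ge|\xi_1|^2/(2|\xi|_\epsilon)$.

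Let $b\notin Z$ and $0<\delta_2<\min(c,2^{2-q}\delta_1)$. We have $\Phi_b(0+)=0$ and $\mu_j\to\mu$. By the second part of Proposition \ref{prop:mono}, there is $\rho>0$ such that, for large $j$,
\begin{equation}\label{eq:small}
s^{2-q}\mu_j(D_s(b'))\le\delta_2\qquad\text{for all }b'\in\overline D_\rho(b),\quad\sqrt{\epsilon_j}\le s\le\rho.
\end{equation}
By Lemma \ref{lem:allard}, over $\overline D_\rho(b)$ the cycle $S_j$ is the graph of a $C^1$ section $u_j$ with $\sqrt{\epsilon_j}\,|\nabla u_j|\le\tau$.

We finish with the usual point-picking argument. Let $b'$ maximize $(\rho-\dist(b,\cdot))|\nabla u_j|$, and suppose that the maximum is at least $2$. Set $s=1/|\nabla u_j(b')|$. Then $s|\nabla u_j|\le2$ on $D_s(b')$, and $\sqrt{\epsilon_j}\le\tau s$. The first paragraph contradicts \eqref{eq:small}. Hence $|\nabla u_j|\le4/\rho$ on $D_{\rho/2}(b)$, and the first paragraph bounds all derivatives of $u_j$ near $b$. By part (1) the limit is $u$.
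\end{proof}

\subsection{($\star$) The role of the higher components}

\begin{example}\label{ex:fibers}
Let $B$ and $X$ be flat complex $2$-tori of unit volume, $M=B\times X$ and $\alpha=\frac12(\omega_B+\omega_X)^2$. Complex surfaces are $\alpha_\epsilon$-calibrated for every $\epsilon$. A constant section has $E_\epsilon=0$, and a fiber has $E_\epsilon=\epsilon$.

Let $S_j$ be a fixed constant section plus a fixed fiber. Then \eqref{eq:hyp} holds and $Z=\emptyset$, but $S_j$ is never a graph near that fiber. So Theorem \ref{thm:main}(4) fails without a condition on $\alpha$.

Now add instead $\lfloor1/\epsilon_j\rfloor$ equidistributed fibers. The energies are bounded and $u$ is constant, but $\mu=\vol_B$. So Theorem \ref{thm:main}(2) fails without the second condition in \eqref{eq:hyp}.
\end{example}

\part{Applications to $G_2$ geometry.}

\section{The $G_2$ case: Convergence to Fueter sections}\label{sec:G2}

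Let $\varphi$ be a $G_2$-structure and $H$ an associative distribution. By \cite[Lemma 7.4]{KP}, $\varphi=\ula+\uom$ with $\alpha_0=\ula$ and $\alpha_2=\uom$. The form $\varphi_\epsilon=\ula+\epsilon\uom$ is a $G_2$-structure with metric $g_\epsilon$. Each unit vector $h\in H$ defines a complex structure $J_h=h\times\cdot$ on $V$. By Theorem \ref{thm:algebra}(2) and \cite[Corollary 5.7, Proposition 7.6]{KP},
\[
\la\cP T,T\ra=\Bigl|\sum_{a=1}^3J_{h_a}Th_a\Bigr|^2
\]
for any positive orthonormal basis $\{h_a\}$ of $H$. So $\cP T=0$ is the \textbf{Fueter equation}.

In applications the $G_2$-structure itself usually depends on $\epsilon$, and the projection becomes a Riemannian submersion only in the limit. We therefore allow the following data:
\begin{itemize}
\item $\pi:M\to B$ is a proper submersion onto a connected oriented $3$-manifold, possibly noncompact.
\item $\varphi$ is a $G_2$-structure for which $\pi$ is a Riemannian submersion with coassociative fibers, $\ula=\pi^*\vol_B$, and $\uom$ is fiberwise closed. The fibers are then hyperk\"ahler.
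\item $\epsilon_j\to0$, and $\varphi^j$ are $G_2$-structures for which the fibers are coassociative. They converge to $\varphi$ in $C^\infty_{loc}$, and $|\varphi^j-\varphi|=O(\sqrt{\epsilon_j})$ locally uniformly.
\end{itemize}
Each $\varphi^j$ is decomposed using its own orthogonal complement of $V$.

\begin{theorem}\label{thm:G2}
Let $S_j$ be locally integral cycles of degree $Q\ge0$, associative for $(\varphi^j)_{\epsilon_j}$, with locally uniformly bounded energy measures. Then conclusions (1)--(3) of Theorem \ref{thm:main} hold, and so does (4) if $Q=1$, with $Z$ of locally finite length. The limit $u$ is a $Q$-valued Fueter section. For almost every $b\in Z$, the bubble $K_b$ is an effective divisor in $(X_b,J_h)$, where $h$ is a unit tangent vector of $Z$.
\end{theorem}

\begin{proof}
Multiply $\varphi^j$ by a positive function tending to $1$, so that its horizontal component is $\pi^*\vol_B$. This preserves the hypotheses and the associative planes. Lemma \ref{lem:point} and the estimates \eqref{eq:two}, \eqref{eq:one} now hold for the $j$-th data, with locally uniform constants. We check the three places where Part 1 used more than this.

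First, Sections \ref{sec:section} and \ref{sec:bubble} apply Lemma \ref{lem:point} to forms of vertical degree at most two. Such a form changes by $o(1)$ when the $j$-th data are replaced by the limit data, also after rescaling. By \eqref{eq:two} this affects no limit.

Second, compactness of $B$ was used only to obtain $\mu=\lambda^{\alpha_2}$. Here that identity holds locally, because the energy density of $S_j$ is $\uom^j(\xi)$. So Proposition \ref{prop:identity}, the first part of Proposition \ref{prop:mono} and Proposition \ref{prop:decay} hold over compact subsets of $B$. This gives (1)--(3).

Third, consider monotonicity for fixed $j$. Define $(\cdot)^\parallel$ using the $j$-th metric and the unit covector in the direction of $dt$. Then \eqref{eq:stokes} holds for $\uom^j$, with the first factor $t$ of the error term replaced by $t+\sqrt{\epsilon_j}$. This gives monotonicity for radii at least $\sqrt{\epsilon_j}$, which is all that \eqref{eq:small} requires. Lemmas \ref{lem:elliptic} and \ref{lem:allard} hold uniformly for large $j$, since the data converge smoothly. This gives (4).

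Finally, $K_b$ is calibrated by $\omega_h$, the K\"ahler form of $J_h$. By King's theorem \cite{Ki}, an integral cycle calibrated by a K\"ahler form is a sum of complex curves with positive multiplicities.
\end{proof}

\begin{corollary}
Let $\varphi$ be a closed $G_2$-structure on a closed manifold, and $\pi$ a Riemannian submersion with coassociative fibers as above. Then Theorem \ref{thm:G2} applies to every sequence of $\varphi_{\epsilon_j}$-associative cycles in a fixed homology class $[S]$, and
\[
\la[\uom],[S]\ra=\frac12\int_B|\nabla u|^2+\int_Z\mathrm{Area}(K_b)\,d\mathcal H^1(b).
\]
\end{corollary}

\begin{proof}
The form $\ula=\pi^*\vol_B$ is closed, hence so is $\uom$. Thus $E_{\epsilon_j}(S_j)=\la[\uom],[S]\ra$.
\end{proof}

\begin{remark}
The closed $G_2$-structures on K3 fibrations considered in \cite[Section 1.3]{Li2}, following \cite{Do}, have the form $\ula+\epsilon(\uom+k\ula)$ for a function $k$; our $\epsilon$ is the square of the parameter used there. They are covered by Theorem \ref{thm:G2}, with $\varphi^j=(1+\epsilon_jk)\ula+\uom$. For $Q=0$ the energy bound is the linear volume bound of \cite{Li2}, and conclusion (2) is proved there.
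\end{remark}

\section{The $G_2$ case: Persistence and examples}\label{sec:persist}

\subsection{Persistence}
The converse direction needs no fibration. It follows from the implicit function theorem, as in McLean's deformation theory \cite{Mc}.

Let $\chi=\chi_1+\chi_2+\chi_3$ be the associator, decomposed by vertical degree. By \cite[Proposition 7.6]{KP}, $\chi_1$ and $\chi_3$ take values in $V$, and $\chi_2$ in $H$. Let $\iota:\Sigma\to M$ be an adiabatic calibrated immersion of a closed $3$-manifold, with $\xi_0>0$. Since $V$ is transverse to $\iota$, nearby submanifolds are parametrized by $\iota_v=\exp_\iota(v)$, with $v\in\Gamma(\iota^*V)$. Identify $\iota_v^*V$ with $\iota^*V$ using a connection on $V$. We call $\iota$ \textbf{nondegenerate} if the linearization of $v\mapsto\iota_v^*\chi_1$ at $v=0$ is injective.

\begin{proposition}
Suppose that $\iota$ is nondegenerate. For each small $\epsilon>0$ there is a unique $v_\epsilon$ near $0$ in $C^{1,1/2}$ such that $\iota_{v_\epsilon}$ is $\varphi_\epsilon$-associative. Moreover $v_\epsilon\to0$ in $C^\infty$.
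\end{proposition}

\begin{proof}
Let $\xi$ be close to a tangent plane of $\iota$, and set $\xi^\epsilon=\sum\epsilon^{i/2}\xi_i$. For small $\epsilon$, $\xi$ is $\varphi_\epsilon$-associative if and only if $\chi(\xi^\epsilon)=0$. The vector $\chi(\xi^\epsilon)$ is orthogonal to the plane $\xi^\epsilon$, which projects onto $H$. So it vanishes as soon as its vertical part does. The associative equation is therefore
\[
\iota_v^*(\chi_1+\epsilon\chi_3)=0.
\]
The left-hand side is a smooth map of $(\epsilon,v)\in\rl\times C^{1,1/2}$ into $C^{0,1/2}$. Up to a positive factor and terms of order zero, its derivative in $v$ at $(0,0)$ is $\sum J_{h_a}\nabla_a$. This operator is elliptic and self-adjoint to leading order, so it has index zero. By nondegeneracy it is invertible. The implicit function theorem gives $v_\epsilon$, and Lemma \ref{lem:elliptic} gives smooth convergence.
\end{proof}

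\subsection{($\star$) Examples}
Let $M=T^3\times X$ with $X$ a compact hyperk\"ahler $4$-manifold, and $\varphi=dx^{123}+\sum dx^a\wedge\omega_a$.

\begin{example}[Nondegeneracy cannot be dropped]
Let $X=\rl^4/\mathbb Z^4$ and $0\ne v\in\mathbb Z^4$. The linear section
\[
u(x)=x^1J_1v+x^2J_2v-2x^3J_3v
\]
solves the Fueter equation and has rank three. Hence $\chi_1$ integrates to zero over its graph, while $\chi_3$ does not. These forms have constant coefficients, and $\chi_1+\epsilon\chi_3$ vanishes on $\varphi_\epsilon$-associative planes. So the homology class of the graph contains no $\varphi_\epsilon$-associative cycle, for any $\epsilon>0$.
\end{example}

\begin{example}[Bubbling occurs]\label{ex:bubble}
Let $X$ be a K3 surface containing a smooth $J_1$-holomorphic sphere $K\cong\mathbb{CP}^1$. Let $\wp$ be the Weierstrass function of the torus with coordinate $x^2+\sqrt{-1}\,x^3$. The sections $u_j=\wp/j:T^3\to K$ have graphs of the form $S^1\times(\text{complex curve})$, so they are $\varphi_\epsilon$-associative for every $\epsilon$. They converge to a constant section away from the circle $Z=S^1\times\{0\}$, and $\Theta=2\,\mathrm{Area}(K)$.

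More generally, let $K$ be any $J_1$-holomorphic curve in $X$. The sum of a constant section and $S^1\times\{0\}\times K$ is associative for every $\epsilon$, and has $K$ as its bubble. Thus bubbles of positive genus occur.
\end{example}

\begin{thebibliography}{GMS98}

\bibitem[All72]{Al} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem[AK00]{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. \textbf{185} (2000), 1--80.

\bibitem[BT19]{BT} C. Bellettini and G. Tian, \emph{Compactness results for triholomorphic maps}, J. Eur. Math. Soc. \textbf{21} (2019), 1271--1317.

\bibitem[DS14]{DS} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. \textbf{24} (2014), 1831--1884.

\bibitem[Don17]{Do} S. Donaldson, \emph{Adiabatic limits of co-associative Kovalev--Lefschetz fibrations}, in Algebra, geometry, and physics in the 21st century, Progr. Math. \textbf{324}, Birkh\"auser, 2017, 1--29.

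\bibitem[Fed69]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[GM12]{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem[GMS98]{GMS} M. Giaquinta, G. Modica and J. Sou\v{c}ek, \emph{Cartesian currents in the calculus of variations I, II}, Springer, 1998.

\bibitem[HL82]{HL} R. Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem[JS02]{JS} R.~L. Jerrard and H.~M. Soner, \emph{Functions of bounded higher variation}, Indiana Univ. Math. J. \textbf{51} (2002), 645--677.

\bibitem[KP26]{KP} K. Kawai and T. Pacini, \emph{Anisotropic calibrations, Fueter maps and mirror symmetry}, arXiv:2605.21161.

\bibitem[Kin71]{Ki} J.~R. King, \emph{The currents defined by analytic varieties}, Acta Math. \textbf{127} (1971), 185--220.

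\bibitem[Li19]{Li1} Y. Li, \emph{Mukai duality on adiabatic coassociative fibrations}, arXiv:1908.08268.

\bibitem[Li26]{Li2} Y. Li, \emph{Calibrated submanifolds, adiabatic limit, and gradient graphs}, arXiv:2608.19700.

\bibitem[Lin99]{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. \textbf{149} (1999), 785--829.

\bibitem[McL98]{Mc} R.~C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998), 705--747.

\bibitem[Rze26]{Rz} J. Rzemieniecki, \emph{On bubbling of Fueter maps}, arXiv:2608.26803.

\bibitem[Wal17]{Wa} T. Walpuski, \emph{A compactness theorem for Fueter sections}, Comment. Math. Helv. \textbf{92} (2017), 751--776.

\bibitem[Whi99]{Wh} B. White, \emph{Rectifiability of flat chains}, Ann. of Math. \textbf{150} (1999), 165--184.

\end{thebibliography}

\end{document}
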